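\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\uu}{\mathfrak u}
\newcommand{\ww}{\mathfrak w}
\newcommand{\PP}{\mathfrak P}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\es}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Stationary measure and exponential mixing for damped wave maps into spheres driven by a white noise}
\author{Claude}
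\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study wave maps from the circle to the sphere $S^{n-1}$, $n\ge3$, subject to a linear friction and to a tangential force that is white in time and regular in space. Without the force, this system is not dissipative: closed geodesics are equilibria of arbitrarily large energy. We prove that, for any positive friction and any amplitude of a non-degenerate noise, there is a unique stationary measure, and that the law of every solution converges to it exponentially fast. The main new point is the existence of a Lyapunov function. It comes from an explicit functional that measures the instability of long geodesics and on which the noise always acts when the energy is large and the dissipation is small.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

We are interested in the long-time behaviour of maps $u(t,\cdot)$ from the circle $\T=\R/\mathbb Z$ to the unit sphere $S^{n-1}\subset\R^n$ that solve the damped stochastic wave map equation
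\begin{align}
\p_t^2u+2\al\,\p_tu-\p_x^2u&=\bigl(|\p_xu|^2-|\p_tu|^2\bigr)u+\Pi_u\p_tW,\label{0.1}\\
(u(0),\p_tu(0))&=(u_0,v_0).\label{0.2}
\end{align}
Here $\al>0$ is the friction coefficient and $\Pi_u=I-u\otimes u$ is the projection to the tangent space at $u$. The noise has the form
\[
W(t,x)=\sum_{j=0}^\infty b_j\beta_j(t)e_j(x),
\]
where the $\beta_j$ are independent standard Brownian motions in $\R^n$, and $e_0=1$, $e_{2j-1}=\sqrt2\cos2\pi jx$, $e_{2j}=\sqrt2\sin2\pi jx$. The real numbers $b_j$ satisfy
\begin{gather}
\sum_{j=0}^\infty(1+j)^4b_j^2<\infty,\label{0.3}\\
|b_j|\ge c\,(1+j)^{-r}\quad\text{for some $c,r>0$ and all $j\ge0$}.\label{0.4}
\end{gather}
We write $\uu_t=(u(t),v(t))$ with $v=\p_tu$, and take as phase space
\[
X=\{(u,v)\in H^2\times H^1:\ |u|=1,\ u\cdot v=0\}.
\]
The norms of $H^1\times L^2$ and $H^2\times H^1$ are denoted by $|\cdot|_0$ and $|\cdot|_1$, and the energy is $\EE(\uu)=\|v\|^2+\|\p_xu\|^2$.

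\smallskip
The Cauchy problem for stochastic wave maps was solved by Brze\'zniak and Ondrej\'at \cite{BO07,BO13}, and small-noise large deviations were obtained in \cite{BGOR}. Much less is known about large times. The ergodic results of \cite{BBNOP} concern solutions that do not depend on $x$. The invariant Gibbs measures of \cite{BJ,Br} belong to the Hamiltonian equation, without force or friction. For \emph{scalar} damped wave equations, exponential mixing is proved in \cite{Ma} for a white noise and in \cite{LWXZZ} for a bounded localised noise. Both papers use the fact that the unforced equation is dissipative.

This property fails for \eqref{0.1}. For every integer $j$, the closed geodesic
\begin{equation}\label{0.5}
u(x)=(\cos2\pi jx,\sin2\pi jx,0,\dots,0)
\end{equation}
is an equilibrium of the unforced equation, with energy $4\pi^2j^2$. Accordingly, the uniform stabilisation of wave maps holds only below the energy of the first closed geodesic \cite{KX,CKX}. The noise supplies energy at a constant rate, and the friction removes none from a static curve. To the best of our knowledge, even the existence of a stationary measure carried by non-constant maps has remained open.

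\smallskip
We settle the questions of existence, uniqueness and rate of mixing.

\begin{mt}
Let $n\ge3$ and $\al>0$, and assume \eqref{0.3} and \eqref{0.4}. Then the Markov family defined by \eqref{0.1} has a unique stationary probability measure $\mu$ on $X$. There are positive numbers $C$, $\delta$, $\kappa$ such that
\begin{equation}\label{0.6}
\bigl|\E_\uu f(\uu_t)-\langle f,\mu\rangle\bigr|\le Ce^{-\delta t}\bigl(|\uu|_1^3+e^{\kappa\EE(\uu)}\bigr)\|f\|_L
\end{equation}
for all $\uu\in X$, $t\ge0$, and bounded Lipschitz functions $f:H^1\times L^2\to\R$. Moreover, $|\uu|_1^2+e^{\kappa\EE(\uu)}$ is integrable with respect to $\mu$.
\end{mt}

No relation between the friction and the size of the noise is required. The restriction $n\ge3$ is necessary, since for $n=2$ the degree of $u(t,\cdot)$ is conserved. We do not treat other targets, or noises with finitely many modes.

\smallskip
The heart of the proof is Theorem \ref{T4}: the energy dissipated in a unit of time tends to infinity in probability when the initial energy does. If the dissipation stays bounded and the energy is $k^2\gg1$, the curve is parametrised with almost constant speed $k$. We then exhibit a functional $Y$ with values in $\R^n$ such that
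\[
\mathrm dY=(kY+\text{bounded terms})\dd t+\text{martingale}.
\]
A trace computation, in which the number $n-2$ appears, shows that the martingale does not degenerate. Thus $Y$ must grow like $e^{kt}$, although it is at most of order $k$. The idea of obtaining a stationary measure from the instability of undamped equilibria was used for finite-dimensional equations by Bedrossian and Liss \cite{BL}. Taking a trace over the coordinate directions is a classical device for proving that harmonic maps into spheres are unstable \cite{Le}.

Higher norms are estimated by means of the transport equations for $|\p_tu\pm\p_xu|^2$, which go back to Pohlmeyer \cite{Po}, and an interaction functional of Glimm--Bony type \cite{Gl,Bo}. Nearby solutions are compared through a feedback on low modes and Girsanov's theorem, as in \cite{Mat,Ha,Od,KS,Ma}. The nonlinearity is not a compact perturbation, but its principal part is normal to the sphere and drops out of the estimate. We let the number of controlled modes grow with time, so that low moments of the higher norms suffice.

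\smallskip
Section \ref{S1} states three properties of the Markov family, and Section \ref{S2} deduces the Main Theorem from them. Section \ref{S3} contains the a priori estimates. The three properties are proved in Sections \ref{S4}--\ref{S6}. The deterministic facts about the Cauchy problem are collected in the Appendix.

\subsection*{Notation}

The spaces $L^2$ and $H^s$ consist of functions from $\T$ to $\R^n$, and $\|\cdot\|$ is the $L^2$ norm. Integrals without limits are taken over $\T$. We write $\langle\cdot,\cdot\rangle$ both for the scalar product in $L^2$ and for the integral of a function against a measure.

\smallskip\noindent
$B(R)=\{\uu\in X:|\uu|_1\le R\}$. This set is compact in $H^1\times L^2$.

\smallskip\noindent
$\|f\|_L$ is the sum of $\sup|f|$ and of the Lipschitz constant of $f$ for $|\cdot|_0$.

\smallskip\noindent
$S_N$ is the orthogonal projection to the span of the modes $e_j$ with $j\le N$. For any real $N\ge1$, we have $\|(I-S_N)w\|\le N^{-1}\|\p_xw\|$.

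\smallskip\noindent
$\LL F$ is the drift of an It\^o process $F$, so that $F(t)-\int_0^t\LL F\dd s$ is a local martingale. Unless stated otherwise, the positive constants $c$ and $C$ depend only on $n$, $\al$, and $\{b_j\}$.

\section{The Markov family and its main properties}\label{S1}

\subsection{Stochastic wave maps}

With $\lambda=|\p_xu|^2-|v|^2$, equation \eqref{0.1} is the It\^o system
\begin{equation}\label{1.1}
\mathrm du=v\dd t,\qquad
\mathrm dv=(\p_x^2u-2\al v+\lambda u)\dd t+\Pi_u\dd W.
\end{equation}
Under \eqref{0.3}, any $\uu\in X$ gives rise to a unique global solution with paths in $C(\R_+;X)$. This is essentially contained in \cite{BO07}; we recover it in Lemma \ref{L7.1} and Section \ref{S3}. The solution is a measurable function of $\uu$ and of the increments of $W$, so that we obtain a Markov family $(\uu_t,\pp_\uu)$. We denote its semigroup by $\PP_t$ and the dual semigroup by $\PP_t^*$. From now on, $n\ge3$, condition \eqref{0.3} holds, and
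\[
\kappa=\frac{\al}{2\sup_jb_j^2}.
\]

\subsection{Statement of the properties}

The first property needs the noise only in the constant mode.

\begin{proposition}[Growth condition]\label{P1}
Suppose that $b_0\ne0$. There is a continuous function $V:X\to[1,\infty)$ such that
\begin{gather}
c\bigl(|\uu|_1^2+e^{\kappa\EE(\uu)}\bigr)\le V(\uu)\le C\bigl(|\uu|_1^6+e^{\kappa\EE(\uu)}\bigr),\label{1.2}\\
\PP_tV\le Ce^{-ct}V+C,\qquad t\ge0,\label{1.3}\\
\pp_\uu\Bigl\{\sup_{t\le1}|\uu_t|_1\ge R\Bigr\}\le CR^{-2}V(\uu),\qquad R>0.\label{1.4}
\end{gather}
\end{proposition}

We set $\ww=\sqrt V$. Let $\uu_*=(u_*,0)$, where $u_*$ is a fixed constant map. In the next statement, it is important that $R'$ does not depend on $\eta$.

\begin{proposition}[Uniform irreducibility]\label{P2}
Suppose that $b_j\neq0$ for all $j$. For any $R\ge1$ there is $R'\ge1$ such that
\[
\inf_{\uu\in B(R)}\pp_\uu\bigl\{\uu_1\in B(R'),\ |\uu_1-\uu_*|_0\le\eta\bigr\}>0\quad\text{for every }\eta>0.
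\]
\end{proposition}

The third property says that two nearby solutions approach each other exponentially fast, up to a small mass that is lost at the integer times $k$.

\begin{proposition}[Squeezing]\label{P3}
Suppose that \eqref{0.4} holds. There is $c_0>0$ such that, for any $R\ge1$ and $\es>0$, one can find $\eta>0$ with the following property. If $\uu,\uu'\in B(R)$ and $|\uu-\uu'|_0\le\eta$, then there are non-negative measures $\nu_k,\nu_k'$ on $X$, $k\ge1$, such that
\begin{gather}
\nu_k(X)=\nu_k'(X),\qquad\langle\ww,\nu_k+\nu_k'\rangle\le\es e^{-c_0k},\label{1.5}\\
\Bigl|\PP_lf(\uu)-\PP_lf(\uu')-\sum_{k=1}^l\langle\PP_{l-k}f,\nu_k-\nu_k'\rangle\Bigr|\le\es e^{-c_0l}\label{1.6}
\end{gather}
for all integers $l\ge0$ and all $f$ with $\|f\|_L\le1$.
\end{proposition}

\section{Proof of the Main Theorem}\label{S2}

We adapt the proof of Harris' theorem given in \cite{HM}.

\step{Step 1: Choice of the parameters.}
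By \eqref{1.3} and Jensen's inequality, there are an integer $T\ge1$ and $L\ge1$ such that $\PP_T\ww\le\ww/4+L$. Put $R=8L$. If $\ww(\uu)\le R$, then, by \eqref{1.2} and \eqref{1.3}, $\uu_{T-1}$ lies in a fixed bounded set with probability at least $1/2$. Let $R'$ be the radius associated with that set in Proposition \ref{P2}.

Choose $\es\le1$ such that $2\es\sum_{k\ge1}e^{-c_0k/2}\le1$, and let $\eta$ correspond to $R'$ and $\es$ in Proposition \ref{P3}. Define
\[
O=\{\uu\in B(R'):|\uu-\uu_*|_0\le\eta/2\}.
\]
By Proposition \ref{P2}, there is $p\in(0,1]$ such that $\pp_\uu\{\uu_T\in O\}\ge p$ whenever $\ww(\uu)\le R$. Finally, set
\[
\beta=\frac{p^2}R,\qquad
\theta=\max\Bigl\{\frac{2+\beta R/2}{2+\beta R},\,1-\frac{p^2}4\Bigr\}<1,
\]
and take $\delta\in(0,c_0/2]$ such that $\theta e^{\delta T}<1$.

\step{Step 2: A renewal inequality.}
Fix $f$ with $\|f\|_L\le1$. For integers $l\ge0$, let
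\[
\Delta_l=\sup_{\uu,\uu'\in X}\frac{|\PP_lf(\uu)-\PP_lf(\uu')|}{2+\beta\ww(\uu)+\beta\ww(\uu')}\le1,
\qquad M_l=\max_{j\le l}e^{\delta j}\Delta_j.
\]
Let $\uu,\uu'\in O$. Since $\nu_k$ and $\nu_k'$ have the same mass, $\ww\ge1$, and $\beta\le1$, we have
$|\langle\PP_{l-k}f,\nu_k-\nu_k'\rangle|\le2\es e^{-c_0k}\Delta_{l-k}$.
Hence \eqref{1.6} and the choice of $\es$ give
\begin{equation}\label{2.1}
|\PP_lf(\uu)-\PP_lf(\uu')|\le e^{-c_0l}+e^{-\delta l}M_l,\qquad\uu,\uu'\in O.
\end{equation}

Now take any $\uu,\uu'\in X$, put $s=\ww(\uu)+\ww(\uu')$, and run two independent solutions up to time $T$. The mean of $\ww(\uu_T)+\ww(\uu_T')$ is at most $s/4+2L$. If $s\ge R$, it follows that
\[
|\PP_{T+l}f(\uu)-\PP_{T+l}f(\uu')|\le\Delta_l(2+\beta s/2)\le\theta\Delta_l(2+\beta s).
\]
If $s<R$, both solutions are in $O$ at time $T$ with some probability $q\ge p^2$. Using \eqref{2.1} on that event, we bound the same difference by
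\[
e^{-c_0l}+e^{-\delta l}M_l\bigl(q+2(1-q)+\beta R/2\bigr)\le e^{-c_0l}+2\theta e^{-\delta l}M_l.
\]
Thus $\Delta_{T+l}\le e^{-\delta l}(\theta M_l+1)$, so that $M_l\le M_{T+l}\le e^{\delta T}(\theta M_l+1)$. The sequence $M_l$ is therefore bounded uniformly in $f$. Applying the Markov property at the fractional part of $t$, together with \eqref{1.3}, we obtain
\begin{equation}\label{2.2}
|\PP_tf(\uu)-\PP_tf(\uu')|\le Ce^{-\delta t}\bigl(\ww(\uu)+\ww(\uu')\bigr),\qquad t\ge0.
\end{equation}

\step{Step 3: The stationary measure.}
By \eqref{2.2} and \eqref{1.3},
\[
|\PP_tf(\uu)-\PP_{t+s}f(\uu)|\le Ce^{-\delta t}\ww(\uu),\qquad s,t\ge0.
\]
The probability measures on $H^1\times L^2$ form a complete space for the dual-Lipschitz distance. Hence $\PP_t^*\delta_\uu$ converges to a measure $\mu$, which does not depend on $\uu$ by \eqref{2.2}, and \eqref{0.6} holds. The function $|\uu|_1^2+e^{\kappa\EE(\uu)}$, extended by $+\infty$ outside $X$, is lower semicontinuous on $H^1\times L^2$. By \eqref{1.2} and \eqref{1.3}, it is $\mu$-integrable, and in particular $\mu(X)=1$.

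Proposition \ref{P3} with $l=1$ shows that $\PP_1f$ is continuous for $|\cdot|_0$ on each compact set $B(R)$. The masses that $\mu$ and $\PP_t^*\delta_\uu$ give to the complement of $B(R)$ tend to zero as $R\to\infty$, uniformly in $t$. We can thus pass to the limit in $\PP_{t+1}f(\uu)=\langle\PP_1f,\PP_t^*\delta_\uu\rangle$, which gives $\PP_1^*\mu=\mu$. By \eqref{0.6} and dominated convergence, $\PP_1^*$ has no other fixed probability measure. Since $\PP_s^*\mu$ is such a measure for every $s\ge0$, we conclude that $\mu$ is stationary and unique. \qed

\section{Estimates for regular solutions}\label{S3}

The identities of this section hold up to the explosion time, which will turn out to be infinite. They follow from It\^o's formula after a mollification in $x$.

\subsection{Energy}

Put $p_\pm=v\pm\p_xu$ and $P_\pm=|p_\pm|^2$. Then
\begin{equation}\label{3.1}
\mathrm dp_\pm=(\pm\p_xp_\pm-2\al v+\lambda u)\dd t+\Pi_u\dd W.
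\end{equation}
Since $p_\pm\cdot u=0$, the nonlinear term disappears from the equation for $P_\pm$:
\begin{equation}\label{3.2}
\mathrm dP_\pm=(\pm\p_xP_\pm-4\al\,p_\pm\cdot v+\sigma)\dd t+2p_\pm\cdot\mathrm dW.
\end{equation}
Here $\sigma(x)=(n-1)\sum_jb_j^2e_j(x)^2$ is a bounded function. We have $\EE=\frac12\int(P_++P_-)$, and therefore
\begin{equation}\label{3.3}
\mathrm d\EE=\bigl(-4\al\|v\|^2+\bar\sigma\bigr)\dd t+2\langle v,\mathrm dW\rangle,\qquad\bar\sigma=\int\sigma.
\end{equation}
Let us write
\[
D_t=\int_0^t\|v(s)\|^2\dd s.
\]
The martingale in \eqref{3.3} has quadratic variation at most $4\sup_jb_j^2\,D_t$. The exponential supermartingale inequality and the choice of $\kappa$ give
\begin{equation}\label{3.4}
\E_\uu\exp\bigl(2\kappa(\EE(\uu_t)-\EE(\uu)+2\al D_t)\bigr)\le e^{2\kappa\bar\sigma t}.
\end{equation}
The same bound holds if $t$ on the left is replaced by a stopping time $\tau\le t$.

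\subsection{Higher norms}

\begin{lemma}\label{L3}
There is a continuous function $Z$ on $X$ such that
\begin{equation}\label{3.5}
c|\uu|_1^2\le Z(\uu)\le C|\uu|_1^6,\qquad\LL Z\le-cZ+C(1+\EE)^3.
\end{equation}
\end{lemma}

\begin{proof}
\step{Step 1: The $L^6$ norm of the derivatives.}
Let $\Lambda=\int(P_+^3+P_-^3)$ and $\Lambda_2=\int(P_+^2+P_-^2)$. As $2v=p_++p_-$, we have $-4\al\,p_\pm\cdot v\le-\al P_\pm+\al P_\mp$. So \eqref{3.2} implies
\begin{equation}\label{3.6}
\LL\Lambda\le-3\al\Lambda+3\al\int F(x,x)\dd x+C\Lambda_2,
\end{equation}
where $F(x,y)=P_+(x)P_-(y)\bigl(P_+(x)+P_-(y)\bigr)$. To cancel the middle term, we introduce
\[
I=\iint\chi(x-y)F(x,y)\dd x\dd y,
\]
where $\chi$ is the periodic function equal to $x-\frac12$ on $(0,1)$, so that $\chi'=1-\delta_0$. The transport terms in \eqref{3.2} contribute to $\LL I$ the quantity
\[
\iint\chi(x-y)(\p_x-\p_y)F=2\int F(x,x)\dd x-2\iint F.
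\]
Each of the other terms of $\LL I$ is bounded by a product of two integrals, one of degree at most four and one of degree at most two in $p_\pm$. The cross-variation terms are at most $C\int|p_\pm|^3\int|p_\mp|$. All these terms, as well as $\iint F$ and $|I|$, are bounded by $C(1+\EE)(1+\Lambda_2)$. Moreover, $\Lambda_2\le(2\EE\Lambda)^{1/2}$ by the Cauchy--Schwarz inequality. Setting $\tilde\Lambda=\Lambda-\frac32\al I$ and using \eqref{3.6} and Young's inequality, we get
\begin{equation}\label{3.7}
|\tilde\Lambda-\Lambda|\le\tfrac12\Lambda+C(1+\EE)^3,\qquad
\LL\tilde\Lambda\le-2\al\Lambda+C(1+\EE)^3.
\end{equation}

\step{Step 2: Second derivatives.}
Let $y=\p_x(v+\al u)$ and $\GG=\|y\|^2+\|\p_x^2u\|^2$. Differentiating \eqref{1.1} in $x$, we find
\begin{equation}\label{3.8}
\LL\GG\le-2\al\GG+2\bigl\langle y,\al^2\p_xu+\p_x(\lambda u)\bigr\rangle+C(1+\EE),
\end{equation}
where the last term bounds the It\^o correction. The constraints imply that $y\cdot u=-v\cdot\p_xu$. With $G=|v|+|\p_xu|$, it follows that
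\[
|y\cdot\p_x(\lambda u)|=|\lambda\,y\cdot\p_xu-(\p_x\lambda)\,v\cdot\p_xu|
\le CG^3\bigl(|y|+|\p_x^2u|+G\bigr).
\]
Since $\int G^6\le C\Lambda$, we obtain
\begin{equation}\label{3.9}
\LL\GG\le-\al\GG+C(1+\Lambda).
\end{equation}

\step{Step 3: Conclusion.}
Put $Z=\GG+A_1\tilde\Lambda+A_2(1+\EE)^3$, where first $A_1$ and then $A_2$ are taken large. By \eqref{3.7}, $Z$ is comparable to $\GG+\Lambda+(1+\EE)^3$, which gives the first part of \eqref{3.5}. The second part follows from \eqref{3.7}, \eqref{3.9}, and the inequality $\LL(1+\EE)^3\le C(1+\EE)^2$, a consequence of \eqref{3.3}.
\end{proof}

We define
\[
V=Z+e^{\kappa\EE},
\]
so that \eqref{1.2} holds. Let $\tau_R$ be the first time at which $|\uu_t|_1\ge R$. By \eqref{3.5} and \eqref{3.4}, we have $\E_\uu Z(\uu_{t\wedge\tau_R})\le C_tV(\uu)$. Hence $\pp_\uu\{\tau_R\le t\}\le C_tR^{-2}V(\uu)$. This proves \eqref{1.4} and shows that solutions are global.

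\section{Growth condition}\label{S4}

\subsection{Dissipation at high energies}

\begin{theorem}\label{T4}
Suppose that $b_0\neq0$. Then, for any $M>0$,
\[
\sup\bigl\{\pp_\uu\{D_1\le M\}:\ \uu\in X,\ \EE(\uu)\ge k^2\bigr\}\to0\quad\text{as }k\to\infty.
\]
\end{theorem}

\begin{proof}
Fix $M,\delta>0$, and assume that $\EE(\uu)=k^2$ with $k\ge1$ and that $\pp_\uu\{D_1\le M\}\ge\delta$. We must show that $k$ is bounded in terms of $M$ and $\delta$. In this proof, the constants may depend on $M$ and $\delta$, but not on $k$ or $\uu$, and we are free to suppose that $k$ is large. Let
\[
\tau_0=1\wedge\inf\{t\ge0:D_t>M\}.
\]

\step{Step 1: The speed is almost constant.}
Put $\rho_\pm=\psi(p_\pm)$, where $\psi(p)=(k^2+|p|^2)^{1/2}$. The gradient of $\psi$ is parallel to $p$ and has length at most $1$, and its Hessian is bounded by $1/k$. By \eqref{3.1},
\[
\mathrm d\rho_\pm=\bigl(\pm\p_x\rho_\pm+O(1+|v|)\bigr)\dd t+\rho_\pm^{-1}p_\pm\cdot\mathrm dW.
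\]
Integrating along the characteristics and using Doob's inequality in $L^2$, we get
\begin{equation}\label{4.1}
\rho_\pm(t,x)=\rho_\pm(0,x\pm t)+r_\pm(t,x),\qquad
\E_\uu\sup_{t\le\tau_0}\|r_\pm(t)\|^2\le C.
\end{equation}
Furthermore, $|\rho_+-\rho_-|=|\psi(p_+)-\psi(-p_-)|\le2|v|$. On the event $\{D_1\le M\}$, we have $\tau_0=1$, and so
\begin{align*}
\iint|\rho_+(0,y)-\rho_-(0,y')|^2\dd y\dd y'
&=\int_0^1\!\!\int|\rho_+(0,x+t)-\rho_-(0,x-t)|^2\dd x\dd t\\
&\le12M+3\sum_\pm\sup_{t\le\tau_0}\|r_\pm(t)\|^2.
\end{align*}
The left-hand side is not random, and the event has probability at least $\delta$. By \eqref{4.1}, the left-hand side is therefore at most $C$. It is the sum of the variances of $\rho_+(0)$ and $\rho_-(0)$ and of the squared difference of their means. Since $\int(\rho_+^2+\rho_-^2)=4k^2$ at time zero, both means equal $\sqrt2\,k+O(1)$. Thus the functions
\[
a_\pm=\rho_\pm-\sqrt2\,k
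\]
satisfy $\|a_\pm(0)\|\le C$. By \eqref{4.1} and Chebyshev's inequality, there is a constant $A>\|a_+(0)\|+\|a_-(0)\|$, independent of $k$ and $\uu$, such that
\begin{equation}\label{4.2}
\pp_\uu\{\tau=1\}\ge\delta/2,\qquad
\tau:=\tau_0\wedge\inf\{t\ge0:\|a_+(t)\|+\|a_-(t)\|\ge A\}.
\end{equation}
In Steps 2--4, we always take $t\le\tau$. Then
\begin{equation}\label{4.3}
P_\pm-k^2=2\sqrt2\,k\,a_\pm+a_\pm^2,\qquad\|a_\pm\|\le A,\qquad|\EE(\uu_t)-k^2|\le Ck.
\end{equation}
In particular, $\|p_\pm\|+\|v\|\le Ck$.

\step{Step 2: An unstable coordinate.}
Let $G_\pm=(k\pm\p_x)^{-1}$. These are convolutions with the kernel $e^{-kx}/(1-e^{-k})$, $0\le x<1$, and with its reflection. The kernel is bounded uniformly in $k$ and has integral $1/k$. Hence $\varphi_\pm=G_\pm u$ satisfies $|\varphi_\pm|\le1/k$, and
\begin{equation}\label{4.4}
\|G_\pm v\|\le k^{-1}\|v\|,\qquad\|G_\pm v\|_{L^\infty}\le C\|v\|.
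\end{equation}
We define
\[
Y=\int\Bigl(v+\tfrac12P_+\varphi_++\tfrac12P_-\varphi_-\Bigr)\dd x\in\R^n,
\]
and note that $|Y|\le Ck$.

Since $\lambda=\frac12(P_++P_-)-2|v|^2$, equation \eqref{1.1} gives
\[
\LL\int v=\tfrac12\int(P_++P_-)u-2\int|v|^2u-2\al\int v.
\]
Next, $\pm\p_x\varphi_\pm=u-k\varphi_\pm$, $\p_t\varphi_\pm=G_\pm v$, and $k^2\int G_\pm v=k\int v$. It follows from \eqref{3.2} that
\begin{align*}
\LL\int P_\pm\varphi_\pm={}&k\int P_\pm\varphi_\pm-\int P_\pm u+k\int v\\
&+\int(P_\pm-k^2)G_\pm v+\int(\sigma-4\al\,p_\pm\cdot v)\varphi_\pm.
\end{align*}
When we add these relations, the large terms $\int P_\pm u$ cancel. By \eqref{4.3} and \eqref{4.4},
\[
\Bigl|\int(P_\pm-k^2)G_\pm v\Bigr|\le C(A+A^2)\|v\|,\qquad
\Bigl|\int(p_\pm\cdot v)\varphi_\pm\Bigr|\le C\|v\|.
\]
We conclude that
\begin{equation}\label{4.5}
\mathrm dY=(kY+f)\dd t+\sum_{j\ge0}b_jT_j\dd\beta_j,\qquad|f|\le C(1+\|v\|^2),
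\end{equation}
where $T_j$ is the $n\times n$ matrix
\[
T_j=\int\bigl(\Pi_u+\varphi_+\otimes p_++\varphi_-\otimes p_-\bigr)e_j\dd x.
\]

\step{Step 3: The noise acts on $Y$.}
Let $\Sigma=\sum_jb_j^2|T_j|^2$, where $|\cdot|$ is the Hilbert--Schmidt norm. The matrices $T_j$ are uniformly bounded, so that $\Sigma\le C$. On the other hand,
\[
\tr T_0=n-1+\langle\varphi_++\varphi_-,v\rangle+\langle\varphi_+-\varphi_-,\p_xu\rangle,
\]
and $\varphi_+-\varphi_-=-2(k^2-\p_x^2)^{-1}\p_xu$. Let $\hat u_j$, $j\in\mathbb Z$, be the Fourier coefficients of $u$. As $\sum_j|\hat u_j|^2=1$ and the function $s\mapsto s/(k^2+s)$ is concave and increasing, Jensen's inequality and \eqref{4.3} yield
\[
-\langle\varphi_+-\varphi_-,\p_xu\rangle
=2\sum_j\frac{4\pi^2j^2}{k^2+4\pi^2j^2}|\hat u_j|^2
\le\frac{2\|\p_xu\|^2}{k^2+\|\p_xu\|^2}\le1+\frac Ck.
\]
Therefore
\[
\tr T_0\ge n-2-\frac{2\|v\|+C}k.
\]
Since $n\ge3$ and $|T_0|^2\ge(\tr T_0)^2/n$, we have, for large $k$,
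\begin{equation}\label{4.6}
\Sigma\ge c_1:=\frac{b_0^2}{4n}\qquad\text{whenever }\|v\|\le k/8.
\end{equation}
(At the geodesic \eqref{0.5} with $j\neq0$ and $k=2\pi|j|$, the matrix $T_0$ is the projection to the directions normal to the plane of the geodesic.)

\step{Step 4: Escape.}
Let $\Phi=(k^{-1}+|Y|^2)^{1/2}$. As a function of $Y$, it is $1$-Lipschitz, and its Hessian is at least $k^{-1}\Phi^{-3}$ times the identity. With $s=k\Phi^2\ge1$, we get from \eqref{4.5}
\[
\LL\Phi\ge\frac{k|Y|^2}\Phi+\frac{\Sigma}{2k\Phi^3}-|f|
=k\Phi\Bigl(1-\frac1s+\frac{\Sigma}{2s^2}\Bigr)-|f|.
\]
If $\|v\|\le k/8$, we may replace $\Sigma$ by $c_1$ here, by \eqref{4.6}. If $\|v\|>k/8$, this replacement costs at most $c_1/(2k\Phi^3)\le c_1\sqrt k/2$, which is less than $\|v\|^2$ for large $k$. The function $1-s^{-1}+c_1s^{-2}/2$ is bounded below by some $c_2>0$ on $[1,\infty)$. So in both cases
\begin{equation}\label{4.7}
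\LL\Phi\ge c_2k\Phi-C(1+\|v\|^2).
\end{equation}
The martingale part $N$ of $\Phi$ satisfies $\mathrm d\langle N\rangle\le\Sigma\dd t\le C\dd t$.

We integrate \eqref{4.7} against the weight $\vartheta(t)=\min\{1,e^{c_2k(1/2-t)}\}$. The function $\vartheta'+c_2k\vartheta$ equals $c_2k$ for $t<1/2$ and vanishes for $t>1/2$. Since $\Phi\ge k^{-1/2}$ and $D_\tau\le M$, on the event $\{\tau=1\}$ we obtain
\[
Cke^{-c_2k/2}\ge\vartheta(1)\Phi(1)\ge\tfrac12c_2\sqrt k-C+\int_0^\tau\vartheta\dd N.
\]
The last integral has second moment at most $C$. Hence $\pp_\uu\{\tau=1\}\le C/k$ for large $k$. In view of \eqref{4.2}, this bounds $k$.
\end{proof}

\subsection{Proof of Proposition \ref{P1}}

Only \eqref{1.3} remains to be proved. By the Cauchy--Schwarz inequality and \eqref{3.4},
\[
\E_\uu e^{\kappa(\EE(\uu_1)-\EE(\uu))}\le e^{\kappa\bar\sigma}\bigl(\E_\uu e^{-4\al\kappa D_1}\bigr)^{1/2}.
\]
The right-hand side is bounded and, by Theorem \ref{T4}, tends to zero as $\EE(\uu)\to\infty$. Thus $\PP_1e^{\kappa\EE}\le\frac12e^{\kappa\EE}+C$. Iterating, and using \eqref{3.4} on the last fraction of a time unit, we get
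\[
\PP_te^{\kappa\EE}\le Ce^{-ct}e^{\kappa\EE}+C.
\]
Finally, localisation and Fatou's lemma in \eqref{3.5} give
\[
\PP_tZ\le e^{-ct}Z+C\int_0^te^{-c(t-s)}\PP_se^{\kappa\EE}\dd s.
\]
The last two inequalities imply \eqref{1.3} with a smaller $c$. \qed

\section{Uniform irreducibility}\label{S5}

Here we prove Proposition \ref{P2}. We use the controlled equation
\begin{equation}\label{5.1}
\p_t^2u+2\al\,\p_tu-\p_x^2u=\lambda u+\Pi_ug,\qquad0\le t\le1.
\end{equation}

\step{Step 1: Exact control.}
We claim that any $\uu=(u_0,v_0)\in B(R)$ can be steered to $\uu_*$ at time $1$ by a control $g$ with $\sup_t\|g(t)\|_{H^1}\le C(R)$.

The maps $u_0$ in question form a precompact subset of $C(\T;S^{n-1})$. So each of them is within uniform distance $1/4$ of a member of a finite family of smooth loops in $S^{n-1}$. Since $n\ge3$, these loops are contractible. For each of them, fix a smooth sphere-valued homotopy $U^s(t,x)$ that coincides with the loop for $t\le1/2$ and with $u_*$ near $t=1$.

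Let $U^f$ be the solution of $\Box U^f=0$ with initial data $(u_0,v_0)$, where $\Box=\p_t^2-\p_x^2$. There is $t_0=t_0(R)\le1/2$ such that $|U^f(t)-u_0|\le1/4$ for $t\le t_0$. Take a smooth function $\zeta(t)$ with values in $[0,1]$ that equals $1$ near $t=0$ and vanishes for $t\ge t_0$. Put
\[
U=\zeta U^f+(1-\zeta)U^s,\qquad u=\Psi(U),\qquad\Psi(U)=U/|U|.
\]
Then $|U|\ge3/4$, and the pair $(u,\p_tu)$ goes from $\uu$ to $\uu_*$. The function
\[
\Box U=\zeta''(U^f-U^s)+2\zeta'\p_t(U^f-U^s)+(1-\zeta)\Box U^s
\]
is bounded in $H^1$ by $C(R)$. As $H^1$ is an algebra, the same is true of
\[
\Box u=\Psi'(U)\Box U+\Psi''(U)(\p_tU,\p_tU)-\Psi''(U)(\p_xU,\p_xU).
\]
Set $g=\Box u+2\al\p_tu-\lambda u$. The identity $|u|=1$ implies $u\cdot g=0$, so that \eqref{5.1} holds. This proves the claim.

\step{Step 2: Finite-dimensional controls.}
The controls $S_Ng$ satisfy the same bound in $H^1$, and $\|g-S_Ng\|\le C(R)/N$. By Lemma \ref{L7.2}, the corresponding solutions stay in a ball $B(R_1)$, where $R_1$ depends on $R$ but not on $N$. At time $1$, they are within $C(R)/N$ of $\uu_*$ in the norm $|\cdot|_0$. Given $\eta$, we fix $N$ so that this distance is at most $\eta/2$.

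\step{Step 3: Conclusion.}
As $\uu$ ranges over $B(R)$, the paths $\xi(t)=\int_0^tS_Ng\dd s$ form a precompact subset of $C([0,1];H^2)$. By Lemma \ref{L7.1}, there is $\delta>0$, independent of $\uu\in B(R)$, with the following property. If $\sup_{t\le1}\|W-\xi\|_{H^2}<\delta$, then $\uu_1$ differs from the endpoint found in Step 2 by at most $\min\{1,\eta/2\}$ in both norms.

Since no $b_j$ vanishes, the support of the law of $W$ contains every continuous $H^2$-valued path that starts at zero. Covering the set of paths $\xi$ by finitely many balls of radius $\delta/2$, we see that the probability of the above event is bounded below. The proposition holds with $R'=R_1+1$. \qed

\section{Squeezing}\label{S6}

\subsection{Construction of a controlled process}

Let $r$ be the exponent in \eqref{0.4}, and let $K_0\ge1$ be a large parameter. We set
\[
A=6r+4,\qquad\omega=\frac\al{4A},\qquad K(t)=K_0e^{\omega t},\qquad h(t)=K_0^{-A}e^{-\al t/2},
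\]
so that
\begin{equation}\label{6.1}
K(t)^Ah(t)=e^{-\al t/4}.
\end{equation}
Let $\uu_t=(u,v)$ be the solution issued from $\uu$. Let $\uu_t'=(u',v')$ be the solution issued from $\uu'$ of system \eqref{1.1}, with the same noise and with the additional force $\Pi_{u'}g$, where
\[
g(t)=\mathbf 1_{\{t<\tau\}}(K^2+\al^2)S_{K^3}w,\qquad w=u-u'.
\]
To define the stopping time $\tau$, put $z=v-v'$, $y=z+\al w$, and
\[
\HH=\|y\|^2+\|\p_xw\|^2+K^2\|w\|^2.
\]
Then $\tau$ is the first time at which
\begin{equation}\label{6.2}
\max\{|\uu_t|_1,|\uu_t'|_1\}\ge K(t)^{1/4}\qquad\text{or}\qquad\HH(t)\ge h(t).
\end{equation}
The feedback is a Lipschitz term, so the process $\uu_t'$ is well defined up to time $\tau$, as in Lemma \ref{L7.1}. After that time, it solves \eqref{1.1}. Note that $|\uu_t-\uu_t'|_0^2\le C\HH(t)$ and $\HH(0)\le CK_0^2\eta^2$. If $K_0$ is large in terms of $R$, and $\eta$ is small in terms of $K_0$, then $\tau>0$.

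\begin{lemma}\label{L6}
If $K_0$ is sufficiently large, then $\LL\HH\le-\al\HH$ for $t<\tau$.
\end{lemma}

\begin{proof}
Let $\lambda'=|\p_xu'|^2-|v'|^2$. We have $\p_tw=y-\al w$ and
\[
\mathrm dy=(\p_x^2w-\al y-K^2w+F_1+F_2)\dd t+(\Pi_u-\Pi_{u'})\dd W,
\]
where $F_1=\lambda u-\lambda'u'$ and $F_2=(K^2+\al^2)w-\Pi_{u'}g$. The It\^o correction for $\HH$ is at most $C\|w\|^2\le CK^{-2}\HH$. Hence
\begin{equation}\label{6.3}
\LL\HH\le(-2\al+2\omega+CK^{-2})\HH+2\langle y,F_1+F_2\rangle.
\end{equation}

Let a bar denote the half-sum of a quantity and its primed counterpart. Then $F_1=\bar\lambda w+(\lambda-\lambda')\bar u$. The constraints give $\bar u\cdot w=0$ and $\bar u\cdot z=-\bar v\cdot w$, so that
\[
y\cdot F_1=\bar\lambda\,y\cdot w-(\lambda-\lambda')\,\bar v\cdot w.
\]
Both terms contain the undifferentiated factor $w$. For $t<\tau$, the first derivatives of $u$ and $u'$ are bounded pointwise by $CK^{1/4}$. It follows that
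\[
|\langle y,F_1\rangle|\le CK^{1/2}\|w\|\bigl(\|y\|+\|\p_xw\|+\|w\|\bigr)\le CK^{-1/2}\HH.
\]
Next, $w-\Pi_{u'}w=(u'\cdot w)u'=-\frac12|w|^2u'$, and so
\[
F_2=(K^2+\al^2)\bigl(-\tfrac12|w|^2u'+\Pi_{u'}(I-S_{K^3})w\bigr).
\]
We have $\|w\|_{L^\infty}\le C\HH^{1/2}$, and $K^4\HH\le1$ by \eqref{6.1}. Therefore
\[
|\langle y,F_2\rangle|\le CK^2\HH^{1/2}\bigl(K^{-1}\HH+K^{-3}\HH^{1/2}\bigr)\le CK^{-1}\HH.
\]
Since $2\omega\le\al/8$, the lemma follows from \eqref{6.3}.
\end{proof}

\subsection{Proof of Proposition \ref{P3}}

\step{Step 1: Change of measure.}
Write $g=\sum_jb_j\theta_je_j$ with $\theta_j\in\R^n$. By \eqref{0.4} and \eqref{6.1},
\[
|\theta|^2:=\sum_j|\theta_j|^2\le CK^{4+6r}\|w\|^2\mathbf 1_{\{t<\tau\}}\le CK^{2+6r}h\le CK_0^{-2}e^{-\al t/4}.
\]
For integers $k\ge1$, define
\[
r_k=\exp\Bigl(-\sum_j\int_{k-1}^k\theta_j\cdot\mathrm d\beta_j-\frac12\int_{k-1}^k|\theta|^2\dd t\Bigr),\qquad\varrho_k=r_1\cdots r_k.
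\]
Let $\mathcal F_t$ be the filtration of the noise. The above bound is deterministic, so that
\begin{equation}\label{6.4}
\E(r_k\mid\mathcal F_{k-1})=1,\qquad
\E\bigl(|r_k-1|\bigm|\mathcal F_{k-1}\bigr)\le CK_0^{-1}e^{-\al k/8}.
\end{equation}
The process $\uu_t'$ solves \eqref{1.1} with $W$ replaced by $W+\int_0^tg\dd s$. By Girsanov's theorem, under the measure $\varrho_k\pp$ it has on $[0,k]$ the law of the solution issued from $\uu'$. Moreover, for any bounded measurable $\phi$,
\begin{equation}\label{6.5}
\E\bigl(r_k\phi(\uu_k')\bigm|\mathcal F_{k-1}\bigr)=\PP_1\phi(\uu_{k-1}').
\end{equation}

\step{Step 2: The measures.}
Put $m_0=1$ and $m_k=\mathbf 1_{\{\tau>k\}}\prod_{i=1}^k(1\wedge r_i)$. Then
\begin{equation}\label{6.6}
0\le m_{k-1}-m_k\le1,\qquad0\le m_{k-1}r_k-m_k\le\varrho_k.
\end{equation}
Define $\nu_k$ and $\nu_k'$ by
\[
\langle\phi,\nu_k\rangle=\E\,(m_{k-1}-m_k)\phi(\uu_k),\qquad
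\langle\phi,\nu_k'\rangle=\E\,(m_{k-1}r_k-m_k)\phi(\uu_k').
\]
By \eqref{6.4}, they have the same mass $s_k=\E(m_{k-1}-m_k)$. The Markov property and \eqref{6.5} give the telescoping identities
\begin{align*}
\PP_lf(\uu)&=\E\,m_lf(\uu_l)+\sum_{k=1}^l\langle\PP_{l-k}f,\nu_k\rangle,\\
\PP_lf(\uu')&=\E\,m_lf(\uu_l')+\sum_{k=1}^l\langle\PP_{l-k}f,\nu_k'\rangle.
\end{align*}
If $m_l>0$, then $\HH(l)<h(l)$. So the left-hand side of \eqref{1.6} is at most
\begin{equation}\label{6.7}
Ch(l)^{1/2}=CK_0^{-A/2}e^{-\al l/4}.
\end{equation}

\step{Step 3: The lost mass.}
We have
\[
m_{k-1}-m_k\le|1-r_k|+(1\wedge\varrho_k)\mathbf 1_{\{k-1<\tau\le k\}}.
\]
The mean of the first term is estimated in \eqref{6.4}. For the second, we consider the possible causes of stopping in \eqref{6.2}.

By Lemma \ref{L6}, $e^{\al(t\wedge\tau)}\HH(t\wedge\tau)$ is a non-negative supermartingale. Hence
\[
\pp\{k-1<\tau\le k,\ \HH(\tau)=h(\tau)\}\le K_0^A\HH(0)e^{-\al(k-1)/2}.
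\]
By \eqref{1.4}, the Markov property, and \eqref{1.3},
\[
\pp\Bigl\{\sup_{k-1\le t\le k}|\uu_t|_1\ge K(k-1)^{1/4}\Bigr\}\le C(R)K_0^{-1/2}e^{-\omega k/2}.
\]
The same estimate holds for $\uu_t'$ under the measure $\varrho_k\pp$. Altogether,
\[
s_k\le C(R)\bigl(K_0^{-1/2}+K_0^{A+2}\eta^2\bigr)e^{-\omega k/2}.
\]
Finally, by \eqref{6.6}, the Cauchy--Schwarz inequality, and \eqref{1.3},
\[
\langle\ww,\nu_k+\nu_k'\rangle\le s_k^{1/2}\bigl(\PP_kV(\uu)^{1/2}+\PP_kV(\uu')^{1/2}\bigr)\le C(R)s_k^{1/2}.
\]
Take $c_0=\omega/4$. Choosing first $K_0$ large and then $\eta$ small, we obtain \eqref{1.5} from the last two inequalities and \eqref{1.6} from \eqref{6.7}. \qed

\section{Appendix}

\subsection{The local Cauchy problem}

Let $W\in C([0,T];H^2)$ with $W(0)=0$, and let $g\in L^\infty(0,T;H^1)$. Consider system \eqref{1.1} with the additional force $\Pi_ug$. Since $u$ is of class $C^1$ in time, an integration by parts shows that the change of unknown $\tilde v=v-\Pi_uW$ transforms it into
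\begin{equation}\label{7.1}
\begin{aligned}
\p_tu&=\tilde v+\Pi_uW,\\
\p_t\tilde v&=\p_x^2u-2\al v+\lambda u+\Pi_ug+(u\cdot W)v+(v\cdot W)u,
\end{aligned}
\end{equation}
where $v=\tilde v+\Pi_uW$. This system makes sense for each fixed path $W$.

\begin{lemma}\label{L7.1}
For any $\uu\in X$, there is a unique maximal solution. It is continuous with values in $X$, and it can cease to exist only if $|\uu_t|_1\to\infty$. Suppose that it exists on $[0,1]$ and that $|\uu_t|_1$, $\|W(t)\|_{H^2}$, and $\|g(t)\|_{H^1}$ are bounded there by $R$. If $\sup_t\|W'-W\|_{H^2}\le\delta(R)$, then the solution driven by $W'$ exists on $[0,1]$, and
\[
\sup_{t\le1}|\uu_t-\uu_t'|_1\le C(R)\sup_{t\le1}\|W-W'\|_{H^2}.
\]
\end{lemma}

\begin{proof}
The linear part $(u,\tilde v)\mapsto(\tilde v,\p_x^2u)$ of \eqref{7.1} generates a strongly continuous group in $H^2\times H^1$. Since $H^1$ and $H^2$ are algebras, the remaining terms define a polynomial map of $(u,\tilde v,W,g)$ from $H^2\times H^1\times H^2\times H^1$ to $H^2\times H^1$. It is Lipschitz on bounded sets. The contraction principle and Gronwall's inequality give all the assertions, except for the constraint.

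If $W$ is smooth, we can include $\p_tW$ in $g$. Then $\phi=|u|^2-1$ solves the linear equation
\[
\p_t^2\phi+2\al\,\p_t\phi-\p_x^2\phi=2(\lambda-u\cdot g)\phi
\]
with zero initial data, so that $\phi=0$. The general case follows by approximating $W$.
\end{proof}

\subsection{The controlled equation}

\begin{lemma}\label{L7.2}
If $\uu\in B(R)$ and $\sup_t\|g(t)\|_{H^1}\le R$, then the solution of \eqref{5.1} exists on $[0,1]$ and stays in a ball $B(C(R))$. Two such solutions, with the same initial data and with controls $g$ and $g'$, satisfy
\[
|\uu_1-\uu_1'|_0\le C(R)\sup_{t\le1}\|g(t)-g'(t)\|.
\]
\end{lemma}

\begin{proof}
The counterpart of \eqref{3.2} is
\[
(\p_t\mp\p_x)P_\pm=-4\al\,p_\pm\cdot v+2p_\pm\cdot g.
\]
Integrating along the characteristics and applying Gronwall's inequality, we bound $P_\pm$ in $L^\infty$ by $C(R)$. We then repeat the computation leading to \eqref{3.9}. The only new term in \eqref{3.8} is $2\langle y,\p_x(\Pi_ug)\rangle\le C(R)\GG^{1/2}$. Hence $\GG$ stays bounded, and the first assertion follows from Lemma \ref{L7.1}.

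On bounded subsets of $X$, and for $g$ bounded in $H^1$, the map $(\uu,g)\mapsto\lambda u+\Pi_ug$ is Lipschitz from $(H^1\times L^2)\times L^2$ to $L^2$. The energy estimate for the linear wave equation and Gronwall's inequality give the second assertion.
\end{proof}

\end{document}
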